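\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\def\dbar{\overline\partial}
\let\wt=\widetilde
\let\wh=\widehat
\let\ve=\varepsilon
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Extension in adjoint transcendental classes]{An Ohsawa--Takegoshi theorem for\\ adjoint transcendental classes and the\\ variation of supercanonical metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, let $S\subset X$ be a connected closed submanifold of codimension $k\geq 1$, and let $\beta$ be a smooth closed semi-positive $(1,1)$-form. We ask when a closed positive current on $S$ which lies in the restriction of the adjoint class
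$$c_1(K_X)+\{\beta\}$$
extends to $X$, and with what estimate. For rational classes on projective manifolds this kind of question is handled by the Ohsawa--Takegoshi theorem \cite{OT}, applied to sections of high multiples of the class. A transcendental class has no sections. We show that the extension theorem holds nevertheless, with the constant of its optimal $L^2$ version \cite{Bl}, \cite{GZ}.

We write $dd^c=\sqrt{-1}\partial\dbar$ and omit the factors $2\pi$ from Chern classes. Fix a smooth volume form $dV$ on $X$, so that $-\Ric(dV)$ represents $c_1(K_X)$. Let $G\leq 0$ be a quasi-psh function \emph{with logarithmic poles along $S$}. This means that $G$ is smooth on $X\setminus S$ and that, in local coordinates $(z,t)$ with $S=\{t=0\}$, we have $G-k\log|t|^2_{h(z)}\to 0$ as $t\to 0$, where $h$ is a continuous hermitian metric on the normal bundle. The Ohsawa measure $dV[G]$ on $S$ is the weak limit of $b\,e^{-(1-b)G}dV$ as $b\downarrow 0$. We make the usual curvature assumption: for some $\delta>0$,
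\begin{equation}\label{curv}
\beta\geq 0,\qquad \beta+(1+\delta)\,dd^cG\geq 0 .
\end{equation}
Functions in $\PSH$ are never identically $-\infty$.

\medskip
\noindent Our main result is the following.

\begin{theorem}\label{main}
Let $\theta:=\beta-\Ric(dV)$. Assume \eqref{curv}, and assume that $S$ is not contained in the non-nef locus of $\{\theta\}$, that is:
\begin{enumerate}
\item[$(\star)$] for every $\ve>0$, some function in $\PSH(X,\theta+\ve\omega)$ is not identically $-\infty$ on $S$.
\end{enumerate}
Then for every $\varphi\in\PSH(S,\theta|_S)$ there exists $\Phi\in\PSH(X,\theta)$ such that
$$\Phi|_S=\varphi,\qquad \int_Xe^{\Phi}dV\leq\Big(1+\frac1\delta\Big)\int_Se^{\varphi}\,dV[G].$$
\end{theorem}

Condition $(\star)$ is necessary for even one function $\varphi$ to extend, and it is automatic if the adjoint class is nef. The class need not be big, and nothing is assumed about the singularities of $\varphi$. The theorem is the transcendental counterpart of the $L^{2/m}$ extension theorem of Berndtsson--P\u aun \cite{BP2}, and of the extension theorems for pluricanonical forms of Hacon--McKernan \cite{HM} and Takayama \cite{Ta}. We prove it in the following weighted form.

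\begin{theorem}\label{weighted}
Assume \eqref{curv}. Let $\gamma$ be a smooth closed real $(1,1)$-form, let $\psi\in\PSH(X,\gamma)$ be not identically $-\infty$ on $S$, and set $\theta:=\beta+\gamma-\Ric(dV)$. Let $\varphi\in\PSH(S,\theta|_S)$ be such that $e^{\varphi-\psi}$ is integrable on $S$. Suppose that one of the following conditions holds.
\begin{enumerate}
\item[(a)] The class $\{\gamma\}$ is nef, and $(\star)$ is satisfied.
\item[(b)] The function $e^{-\psi}$ is integrable on $X$ and on $S$, and for every $\ve>0$ some function in $\PSH(X,\theta+\ve\omega)$ is $\geq\varphi$ on $S$.
\end{enumerate}
Then there exists $\Phi\in\PSH(X,\theta)$ such that $\Phi|_S=\varphi$ and, simultaneously for all $b\in(0,1]$,
\begin{equation}\label{est}
b\int_Xe^{\Phi-\psi-(1-b)G}dV\leq\Big(1+\frac b\delta\Big)\int_Se^{\varphi-\psi}\,dV[G].
\end{equation}
\end{theorem}

\medskip

The principal application is to the situation studied by M.~P\u aun in \cite{Pa}. Let $p:X\to Y$ be a surjective map with connected fibers between compact K\"ahler manifolds, with $0<\dim Y<n$. Let $Y_0$ be the set of its regular values, and $X_0:=p^{-1}(Y_0)$. Given a volume form $dV_Y$, we set
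\begin{equation}\label{rel}
\theta:=\beta-\Ric(dV)+p^\star\Ric(dV_Y),\qquad dV_y:=\frac{dV}{p^\star dV_Y}\Big|_{X_y}.
\end{equation}
Thus $\theta$ represents $c_1(K_{X/Y})+\{\beta\}$. The \emph{relative supercanonical potential} is defined at a point $x\in X_y$, $y\in Y_0$, by
$$\varphi_{\rm can}(x):=\sup\Big\{\varphi(x):\ \varphi\in\PSH(X_y,\theta|_{X_y}),\ \int_{X_y}e^\varphi dV_y\leq 1\Big\}.$$
The metric it defines does not depend on the choice of the volume forms.

\begin{theorem}\label{fibration}
Let $\beta\geq0$, and assume that $c_1(K_{X_y})+\{\beta\}|_{X_y}$ is pseudo-effective for one $y\in Y_0$.
\begin{enumerate}
\item[(i)] Let $t$ be a coordinate system centered at any point $y\in Y_0$, and let $B=\{|t|<r\}$ with $r$ small enough. Every $\varphi\in\PSH(X_y,\theta|_{X_y})$ is the restriction of a function $\Phi\in\PSH(p^{-1}(B),\theta)$ such that, for the Lebesgue measure $d\lambda$,
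$$\frac1{\lambda(B)}\int_{B}\Big(\int_{X_t}e^\Phi dV_t\Big)d\lambda(t)\leq\int_{X_y}e^\varphi dV_y .$$
\item[(ii)] The function $\varphi_{\rm can}$ is $\theta$-psh on $X_0$, and it extends to a $\theta$-psh function on $X$.
\end{enumerate}
\end{theorem}

Product families show that the constant in (i) is sharp. By (ii), the class $c_1(K_{X/Y})+\{\beta\}$ contains a closed positive current which is canonically attached to $(p,\beta)$ and has minimal singularities on every smooth fiber.

Supercanonical metrics were introduced by H.~Tsuji \cite{Ts}, who proved their psh variation for projective families. Berman and Demailly \cite{BD} defined them for adjoint classes on K\"ahler manifolds, in the form used above. The projective argument rests on the positivity of Bergman kernel metrics \cite{BP1}, and as far as we know the K\"ahler case was open. The known transcendental results of this type concern a different metric, the twisted K\"ahler--Einstein one. Its psh variation is the main theorem of \cite{Pa} when the adjoint class is K\"ahler on the fibers. Li, P\u aun, Wang and Zhou \cite{LPWZ} recently extended this to big classes, and deduced Siu's conjecture on the invariance of plurigenera. Their method produces one particular metric with minimal singularities on the fibers, whereas (i) extends an arbitrary one. We use their theorem to verify $(\star)$.

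Finally, every K\"ahler class is proportional to an adjoint class, and we obtain the next statement.

\begin{corollary}\label{kahler}
There are constants $m_0$ and $C$, depending only on $\omega$, $dV$ and $G$, with the following property. For any real $m\geq m_0$, every $\varphi\in\PSH(S,\omega|_S)$ has an extension $\Phi\in\PSH(X,\omega)$ such that
$$\int_Xe^{m\Phi}dV\leq\Big(1+\frac Cm\Big)\int_Se^{m\varphi}dV[G].$$
\end{corollary}

\noindent The extension of $\omega$-psh functions was proved for Hodge classes by Coman, Guedj and Zeriahi \cite{CGZ}. For K\"ahler currents with analytic singularities in an arbitrary K\"ahler class it is due to Collins and Tosatti \cite{CT}.

\medskip

\noindent The plan of the article is as follows. Section 2 recalls the argument for an ample line bundle and lists what goes wrong without one. Section 3 contains the proof of Theorem \ref{weighted}, of which Theorem \ref{main} is the case $\gamma=0$, $\psi=0$. The proof takes place on the canonical model constructed by Hacon and Xie \cite{HX}. Their theorem is not needed when $\{\theta\}$ is nef, because the model is then $X$ itself. The applications are proved in Section 4.

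\section{Extension of currents: review of the projective case}

Suppose that $\theta$ is the curvature of a hermitian line bundle $L$, that $L$ is ample, and that $\varphi$ is smooth and strictly $\theta$-psh. The following argument is a variant of the one in \cite{BP2}. Among the $\theta$-psh functions which are $\geq\varphi$ on $S$, let $\Phi$ minimize $\int_Xe^\Phi dV$. For large $m$ there is a tuple $f$ of sections of $mL|_S$ with $e^{m\varphi}\leq|f|^2\leq(1+o(1))e^{m\varphi}$. The optimal $L^2$ theorem extends it to a tuple $F$ such that
$$\int_X|F|^2e^{-(m-1)\Phi}dV\leq\Big(1+\frac1\delta+o(1)\Big)\int_Se^\varphi dV[G].$$
The function $\Phi'=\frac1m\log|F|^2$ competes with $\Phi$, and by convexity
\begin{equation}\label{amgm}
e^{\Phi'}\leq\Big(1-\frac1m\Big)e^{\Phi}+\frac1m\,e^{m\Phi'-(m-1)\Phi}.
\end{equation}
Minimality gives $\int e^\Phi dV\leq\int|F|^2e^{-(m-1)\Phi}dV$, which is the desired bound.

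For a transcendental K\"ahler class, Dirichlet's theorem provides multiples which are integral up to an error $m^{-\nu}$, with $\nu>0$ small. One obtains smooth line bundles on which $\dbar^2$ is small but not zero. This device comes from Demailly's approach to the transcendental Morse inequalities, see \cite{La}, and it is close in spirit to \cite{Do}. Two difficulties appear.

First, the estimate uses the non-integrable weight $e^{-G}$, and the errors add up as one approaches $S$. We regularize $\Phi$ at the scale $e^{-m^2}$, so that only the range $-G=O(m^3)$ matters. We then cross this range in a bounded number of steps, and reduce the error after each step.

Second, the logarithm of an almost holomorphic section is not almost psh near its zeros. We repair this by taking a maximum with a global function built from the error terms. The operation costs some positivity, which we recover from a strictly positive metric with minimal singularities. Such a metric exists on the canonical model.

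\section{Approximate sections and their extension}

Throughout this section we set $s:=-G\geq0$. We will often use the following consequence of Hartogs' lemma: if quasi-psh functions $\Phi_j$, with a uniform lower bound on $dd^c\Phi_j$, converge to $\Phi$ in $L^1$, then $\Phi\geq\limsup\Phi_j$ at every point. Hence lower bounds on $S$ pass to the limit. Upper bounds for integrals do so by Fatou's lemma.

\subsection{A first reduction}\label{reduction}

A \emph{density} is a non-zero finite combination $c(t)$, with positive coefficients, of the functions $be^{-bt}$, $0<b\leq 1$. We put
$$C_c:=\frac{c(0)}\delta+\int_0^\infty c(t)\,dt .$$

\begin{proposition}\label{core}
With the notation of Theorem \ref{weighted}, replace {\rm(a)} and {\rm(b)} by the following assumptions.
\begin{enumerate}
\item The function $\psi$ has analytic singularities, and $e^{-\psi}$ is integrable on $X$ and on $S$.
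\item $\gamma+dd^c\psi$ is a K\"ahler current.
\item The class $\{\theta\}$ contains a K\"ahler current whose potential is not identically $-\infty$ on $S$.
\item Either $\psi$ is smooth, or some function in $\PSH(X,\theta)$ is $\geq\varphi$ on $S$.
\end{enumerate}
Then for every density $c$ there is $\Phi\in\PSH(X,\theta)$ with $\Phi|_S\geq\varphi$ and
$$\int_Xe^{\Phi-\psi}c(s)e^s\,dV\leq C_c\int_Se^{\varphi-\psi}dV[G].$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{weighted}, granting Proposition \ref{core}]
Under the assumptions of the proposition, we first show that a single $\Phi$ with $\Phi|_S\geq\varphi$ satisfies \eqref{est} for all $b$. By compactness it suffices to treat finitely many values $b_1,\dots,b_l$. Let $J_i(\Phi)$ be the left side minus the right side of \eqref{est} for $b=b_i$. It is finite, see \eqref{tight} below. Consider the set of $x\in\mathbb R^l$ such that $x_i\geq J_i(\Phi)$ for all $i$, for some $\Phi\in\PSH(X,\theta)$ with $\Phi|_S\geq\varphi$. This set is closed. It is convex because $\log(ae^{\Phi_1}+(1-a)e^{\Phi_2})$ is $\theta$-psh for $0\leq a\leq1$. If it did not contain $0$, there would be $a_i\geq0$ with $\sum a_iJ_i(\Phi)>0$ for all such $\Phi$. This contradicts the proposition for $c=\sum a_ib_ie^{-b_it}$.

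In the situation of the theorem, \cite{D92} gives functions $\psi_j\downarrow\psi$ with analytic singularities such that $\gamma+dd^c\psi_j\geq-\ve_j\omega$, where $\ve_j\downarrow0$. In case (a) they can be taken smooth, cf.\ also \cite{BK}. The proposition applies to the data $(\gamma+2\ve_j\omega,\psi_j)$. A limit $\Phi$ of the resulting functions is $\theta$-psh, is $\geq\varphi$ on $S$, and satisfies \eqref{est} for all $b$.

It remains to see that $\Phi|_S=\varphi$. As $b\to0$, the measure $be^{(1-b)s}dV$ concentrates on $S$. In coordinates $(z,t)$ it is, up to a factor tending to $1$ along $S$, a superposition of uniform measures on the spheres $|t|_{h(z)}={\rm const}$. For any continuous $\psi'\geq\psi$, the mean value inequality in $t$ therefore gives
$$\int_Se^{\Phi-\psi'}dV[G]\leq\liminf_{b\to0}\,b\int_Xe^{\Phi-\psi'+(1-b)s}dV\leq\int_Se^{\varphi-\psi}dV[G].$$
Let $\psi'\downarrow\psi$. Since $\Phi\geq\varphi$ on $S$, these two quasi-psh functions on $S$ agree almost everywhere, hence everywhere.
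\end{proof}

The rest of this section is the proof of Proposition \ref{core}.

\subsection{Passing to the canonical model}\label{model}

The current $T:=\beta+\gamma+dd^c\psi$ is a K\"ahler current with analytic klt singularities. On a log resolution it is the sum of a divisor and of a nef and big part, so it defines a generalized klt pair with big boundary. The adjoint class $\{\theta\}$ of this pair is big. The existence of log terminal models and the transcendental base-point-free theorem give the following.

\begin{theorem}[\cite{HX}]
There are a normal compact complex space $X'$ with a K\"ahler form $\omega'$, and a bimeromorphic map $X\dashrightarrow X'$ whose inverse contracts no divisor, with the following property. On a resolution $\pi:\wh X\to X$, $q:\wh X\to X'$ of this map,
$$\pi^\star\{\theta\}=\{q^\star\omega'\}+\{E\},$$
where $E$ is an effective $q$-exceptional real divisor.
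\end{theorem}

Let $U_0\subset X$ be the largest open set on which the map is an isomorphism. We also view it as a subset of $X'$, where its complement has codimension at least two. We take $\pi$ to be a composition of blow-ups with centers outside $U_0$. Let $V\in\PSH(X,\theta)$ satisfy $\pi^\star(\theta+dd^cV)=q^\star\omega'+[E]$, and put
$$U:=U_0\setminus\{\psi=-\infty\},\qquad\mu:=e^{V-\psi}dV,\qquad\mu_S:=e^{V-\psi}dV[G].$$
On $U$, the measure $\mu$ is a smooth volume form with $\Ric(\mu)+\omega'=T$.

Since $X'$ is normal, holomorphic and psh functions extend across $X'\setminus U_0$. In particular, for any $\Phi\in\PSH(X,\theta)$ the difference $\Phi-V$ comes from an $\omega'$-psh function on $X'$, and so it is bounded above. Also, let $B\subset X'$ be open. A function in $L^2(B,\mu)$ which is holomorphic outside a nowhere dense analytic set is holomorphic on $B$. Its supremum on a compact subset is at most a constant times its $L^2$ norm, because on $\wh X$ the density of $\mu$ is locally bounded below by the squared modulus of a non-zero holomorphic function.

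We recall the extension theorem on Stein manifolds.

\begin{theorem}[\cite{Oh}, \cite{GZ}]\label{stein}
Let $\Omega$ be a Stein manifold, and let $\Psi\leq0$ have logarithmic poles along a closed submanifold $\Sigma$. Let $dv$ be a smooth volume form with $\Ric(dv)\geq0$ and $\Ric(dv)+(1+\delta)dd^c\Psi\geq0$. Then every holomorphic $f\in L^2(\Sigma,dv[\Psi])$ has a holomorphic extension $F$ with $\int_\Omega|F|^2dv\leq C_\delta\int_\Sigma|f|^2dv[\Psi]$.
\end{theorem}

We will apply this on Stein open sets $B\subset X'$. To do so we remove a hypersurface of $B$ which contains $B\setminus U$ but no component of $\Sigma$, and then extend the result across it by the remark above.

\begin{lemma}\label{bounded}
The manifold $S$ meets $U$, and $\varphi_0:=\varphi-V$ is bounded above on $S\cap U$.
\end{lemma}

\begin{proof}
By (3) and \cite{D92}, there is a K\"ahler current $\theta+dd^c\Phi$ which is smooth near a general point $x\in S$. Then $V\geq\Phi-C$ is bounded near $x$, so $E$ avoids the fibers of $\pi$ near $x$. The form $q^\star\omega'=\pi^\star(\theta+dd^cV)$ vanishes along these connected fibers, and so $X\dashrightarrow X'$ is holomorphic near $x$. The strictly positive form $\theta+dd^c\Phi$ has a local potential pulled back from $X'$, so the fibers of this map are discrete near $x$. Zariski's main theorem gives $x\in U_0$, and $\psi(x)>-\infty$ since $x$ is general.

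The second assertion is clear if $\varphi$ is dominated by a function in $\PSH(X,\theta)$. So assume that $\psi$ is smooth. Let $S'$ be the normalization of the strict transform of $S$ in $X'$, and let $\wh S$ be a resolution of $S$ which maps to $\wh X$. We claim that $\wh S\to S'$ contracts every component $D$ of $E|_{\wh S}$.

Suppose that it does not. Over a small Stein open set $B\subset X'$ meeting the image of $D$, choose a meromorphic function on $S'$ with a simple pole along that image and no other pole. Multiply it by a high power of a function which vanishes on the images of the exceptional divisors of $\wh S\to S'$, but not identically along the image of $D$. The product $f$ has on $\wh S$ a simple pole along $D$ and no other pole. As the density of $\mu_S$ vanishes to a positive order along $D$, we have $f\in L^2(\mu_S)$ after shrinking $B$. Apply Theorem \ref{stein} with $dv=e^{-\rho}\mu$, where $dd^c\rho=\omega'$. It extends $f$ holomorphically to $B$, which is absurd.

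By the claim, $\varphi_0$ is $\omega'$-psh on $S'$ outside a set of codimension at least two. Hence it is bounded above.
\end{proof}

Our task is now to find $u\in\PSH(\wh X,q^\star\omega')$ such that
\begin{equation}\label{goal}
u\geq\varphi_0\ \hbox{ on }S\cap U,\qquad\int e^ud\mu_c\leq C_c\,I,
\end{equation}
where
$$\mu_c:=c(s)e^s\mu,\qquad I:=\int_Se^{\varphi_0}d\mu_S.$$
We write $\mu_b$ for $\mu_c$ when $c=be^{-bt}$. Two further reductions can be made, each followed by a passage to the limit.

\smallskip

\noindent\emph{Strict positivity on $\wh X$.} Fix a K\"ahler form $\wh\omega\geq\pi^\star\omega+q^\star\omega'$. There is a quasi-psh function $\tau\leq0$ on $X$ with analytic singularities and polar set $X\setminus U$, such that $dd^c\tau\geq\wh\omega-C\omega$ on $U$. We replace $\psi$ by $\psi+\ve_0\tau$ with $\ve_0>0$ small. This increases $\mu$, and it changes $I$ arbitrarily little. By \eqref{curv} and (2) we may thus assume that, for some $\sigma>0$,
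\begin{equation}\label{gap}
\Ric(\mu)+\omega'+\ell\,dd^cG\geq2\sigma\wh\omega\quad\hbox{on }U^*:=U\setminus S,\quad 0\leq\ell\leq1+\delta.
\end{equation}
For small $a>0$ the function $e^{-(1+a)\psi-a\tau}$ is integrable on $X$ and on $S$. By \cite{DK}, its integrals over the local slices $t={\rm const}$ near $S$ are uniformly bounded. Hence each $\mu_c$ has an $L^{p}$ density for some $p>1$, and
\begin{equation}\label{tight}
\sup_{0<b\leq1}\int_Xe^{-a\tau}d\mu_b<\infty .
\end{equation}
It follows that $\mu_b\to\mu_S$ weakly as $b\to0$.

\smallskip

\noindent\emph{Regularity of $\varphi_0$.} The form $q^\star\omega'$ is semi-positive and big on $\wh S$, and $\varphi_0$ is $q^\star\omega'$-psh there by Lemma \ref{bounded}. By \cite{D92}, $\varphi_0$ is an $L^1$ limit of potentials of K\"ahler currents with analytic singularities. These potentials are uniformly bounded above, so the corresponding integrals $I$ converge. We resolve their singularities and slightly perturb the coefficients of the resulting divisors. After replacing $\wh S$ by a higher model, we may thus assume that
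\begin{equation}\label{nice}
q^\star\omega'+dd^c\varphi_0=\omega_1+[D_1]\quad\hbox{on }\wh S,
\end{equation}
with $\omega_1$ a K\"ahler form and $D_1$ an effective rational divisor.

\subsection{The extremal potential}\label{extremal}

Fix $M>0$. Among the functions $u\in\PSH(\wh X,q^\star\omega')$ with
\begin{equation}\label{constraints}
u\geq-M,\qquad u\geq\varphi_0\ \hbox{ on }S\cap U,
\end{equation}
choose one which minimizes $\int e^ud\mu_c$. It exists by compactness, since large constants satisfy \eqref{constraints}. We will prove that
\begin{equation}\label{target}
\int e^ud\mu_c\leq C_c\,I+e^{-M}\mu_c(X),
\end{equation}
and \eqref{goal} follows as $M\to\infty$. Adding a constant to $V$ and to $M$, and subtracting it from $u$ and $\varphi_0$, does not affect \eqref{target}. So we assume that $-M\leq u\leq-1$.

Fix also $\ve\in(0,1)$. From now on the symbols $C$, $O(\cdot)$ and $o(\cdot)$ refer to a large integer $m$. They may depend on everything chosen so far, but the constants do not depend on $m$.

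\begin{lemma}\label{regul}
For large $m$ there are smooth functions $u_m\leq-1/2$ on $\wh X$ such that:
\begin{enumerate}
\item $q^\star\omega'+dd^cu_m\geq-Cm^{-2}\wh\omega$;
\item $u_m(x)\geq u(x')$ whenever ${\rm dist}_{\wh\omega}(x,x')\leq e^{-m^2}$;
\item $\int(e^{u_m}-e^u)\,d\mu_c=O(m^{-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is a quantitative form of the method of \cite{BK}. In a chart where $q^\star\omega'=dd^c\rho$, let $m_r(x)$ and $a_r(x)$ be the supremum and the mean of $u+\rho$ on the ball $B(x,r)$. The function $m_r$ is continuous and psh in $x$. It is bounded, increasing and convex in $\log r$. Take $r=Ce^{-m^2}$ with $C$ large. By convexity, multiplying $r$ by a bounded factor changes $m_r$ by $O(m^{-2})$. Hence the functions $m_r-\rho$ attached to finitely many charts differ by $O(m^{-2})$ on the overlaps. We patch them by taking a maximum after adding cut-off functions of size $O(m^{-2})$. We then smooth the result by Richberg's theorem and add a constant $O(m^{-2})$. This gives (1) and (2).

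For $x'\in B(x,r)$, apply the mean value inequality on $B(x',2r)$ to the non-negative superharmonic function $m_{3r}(x)-u-\rho$. We obtain $m_{3r}-a_r\leq4^n(m_{3r}-m_r)=O(m^{-2})$. The function $a_r-u-\rho$ is bounded, and it is $O(r)$ in $L^1$. Now (3) follows from H\"older's inequality.
\end{proof}

\subsection{Approximate sections}

Cover $X'$ by finitely many small Stein open sets $B_i$ on which $\omega'=dd^c\rho_i$. We can arrange that $\rho_i-\rho_j=2\,{\rm Re}\,h_{ij}$, with $h_{ij}=-h_{ji}$ holomorphic. We also arrange that these data are defined on larger Stein sets $B_i\Subset B_i'\Subset B_i''$ and on neighborhoods of their closures. The sums $h_{ij}+h_{jl}+h_{li}$ are locally constant and purely imaginary, and they take finitely many values. Set $g_{ij}:=e^{mh_{ij}}$. By Dirichlet's theorem there is $\nu>0$, depending only on the covering and the $h_{ij}$, such that for infinitely many $m$ the divisor $mD_1$ is integral and
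$$g_{ij}g_{jl}g_{li}=e^{\sqrt{-1}\,r_{ijl}},\qquad|r_{ijl}|\leq\kappa:=m^{-\nu}.$$
We only consider these values of $m$.

An \emph{approximate section} is a family $f=(f_i)$ of holomorphic maps $f_i:B_i\to\mathbb C^N$. No constant below depends on $N$. The pointwise norm of a function on $B_i$ will always include the factor $e^{-m\rho_i/2}$. We set
$$|f|:=\max_i|f_i|,\qquad\Delta f:=\max_{i,j}|f_i-g_{ij}f_j|,$$
where the maxima are over the sets containing the given point. We denote by $\|\cdot\|_c$, $\|\cdot\|_b$ and $\|\cdot\|_*$ the $L^2$ norms with respect to the product of $e^{-(m-1)u_m}$ with $\mu_c$, $\mu_b$ and $e^s\mu$ respectively.

Let $(\chi_i)$ be a smooth partition of unity on $X'$ subordinate to $(B_i)$. For large $m$, the real cochain $(r_{ijl})$ is a cocycle, because its coboundary is small and takes values in $2\pi\mathbb Z$. Put
$$r_{ij}:=\sum_l\chi_lr_{ijl},\qquad \wt g_{ij}:=g_{ij}e^{-\sqrt{-1}\,r_{ij}},\qquad A_i:=\sqrt{-1}\sum_l\chi_l\,\dbar r_{il}.$$
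The $\wt g_{ij}$ are the transition functions of a smooth line bundle $L$, with metric $e^{-m\rho_i}$. The operators $\dbar+A_i$ glue to the $(0,1)$-part $D$ of a unitary connection on $L$. The forms $A_i$ and $dA_i$ are $O(\kappa)$ with respect to $\omega'$, hence with respect to $\wh\omega$. In particular $D^2=O(\kappa)$. An approximate section $f$ gives a smooth section $\wt f$ of $L\otimes\mathbb C^N$, namely $\wt f_i:=\sum_j\chi_j\wt g_{ij}f_j$, and
\begin{equation}\label{smoothing}
|\wt f|\leq|f|,\qquad|\wt f_i-f_i|+|D\wt f|_{\wh\omega}\leq C(\Delta f+\kappa|f|).
\end{equation}

On $U^*$ we regard sections of $L$ as $(n,0)$-forms with values in $L\otimes K_X^{-1}$, where $K_X^{-1}$ carries the metric $e^{-(m-1)u_m}\mu$. The $(1,1)$-part of the curvature of this bundle is
$$\Theta_m=(m-1)(\omega'+dd^cu_m)+\omega'+\Ric(\mu)+O(\kappa)\,\wh\omega.$$
By \eqref{gap} and Lemma \ref{regul}, for large $m$ we have
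\begin{equation}\label{positive}
\Theta_m+\ell\,dd^cG\geq\sigma\wh\omega,\qquad0\leq\ell\leq1+\delta .
\end{equation}
The same bound holds for the Chern connection on $B_i$, that is, without the term $A_i$. The manifolds $U^*$ and $B_i\cap U^*$ carry complete K\"ahler metrics, so H\"ormander's estimate is available on $B_i\cap U^*$, cf.\ \cite{D82}. On $U^*$ we use the following substitute.

\begin{lemma}\label{solve}
Let $(\Omega,\varpi)$ be a K\"ahler $n$-fold which admits a complete K\"ahler metric. Consider a hermitian line bundle on $\Omega$ with a unitary connection. Let $D$ be the $(0,1)$-part of the connection and $\Theta$ the $(1,1)$-part of its curvature, and assume that $|D^2|_\varpi\leq\kappa$. Let $\eta,\lambda>0$ be smooth functions such that $\eta+\lambda\leq H^2$ and
$$\Gamma:=\eta\,\Theta-dd^c\eta-\lambda^{-1}\sqrt{-1}\,\partial\eta\wedge\dbar\eta>0.$$
Let $g$ be a smooth $(n,1)$-form with values in the bundle, or a tuple of such forms, with $Dg\in L^2$ and $A^2:=\int\langle[\Gamma,\Lambda]^{-1}g,g\rangle<\infty$. Then there is an $(n,0)$-form $v$ such that
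$$\int_\Omega\frac{|v|^2}{\eta+\lambda}\leq A^2,\qquad\|g-Dv\|^2\leq HA\big(\|Dg\|+\kappa HA\big).$$
\end{lemma}

\begin{proof}
Suppose first that $\varpi$ is complete. For compactly supported $(n,1)$-forms $\xi$ we have the twisted Bochner--Kodaira inequality
$$\|(\eta+\lambda)^{1/2}D^*\xi\|^2+\|\eta^{1/2}D\xi\|^2\geq\int\langle[\Gamma,\Lambda]\xi,\xi\rangle .$$
Its proof, see \cite{D00}, uses two facts: the K\"ahler commutation relations, and the identification of the anticommutator of the two parts of the connection with the $(1,1)$-curvature. Both hold for every unitary connection, so the relation $D^2=0$ is not needed.

Complete the space of test forms with respect to the left side. Since $\Gamma>0$, the Riesz theorem gives $\xi\in L^2_{\rm loc}$ such that $v:=(\eta+\lambda)D^*\xi$ and $w:=\eta D\xi$ satisfy
$$g=Dv+D^*w,\qquad\int\frac{|v|^2}{\eta+\lambda}+\int\frac{|w|^2}\eta\leq A^2 .$$
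This equation for $\xi$ is elliptic, so $v$ and $w$ are smooth. Put $R:=D^*w$. Then $DR=Dg-D^2v$. For a cut-off function $\zeta$ with $0\leq\zeta\leq1$,
$$\|\zeta R\|^2=\langle D(\zeta^2R),w\rangle\leq\|DR\|\,\|w\|+2\sup|d\zeta|\,\|\zeta R\|\,\|w\|.$$
By completeness we get $\|R\|^2\leq\|DR\|\,\|w\|$. This is the assertion, because $\|v\|,\|w\|\leq HA$.

In general we add to $\varpi$ a small multiple of a complete metric. This does not increase $A$, $\|Dg\|$ or $|D^2|$, see \cite{D82}, and we take a weak limit.
\end{proof}

\subsection{The extension of approximate sections}

Choose a smooth function $\vartheta$ on $[0,\infty)$ and numbers $0<x_0<x_1$ such that
$$\vartheta=0\ \hbox{ on }[0,x_0],\qquad\vartheta=1\ \hbox{ on }[x_1,\infty),\qquad0\leq\vartheta'(x)\leq(1+\ve)e^{-x}.$$
Let $\|\cdot\|'_b\leq\|\cdot\|_b$ be the norm obtained by integrating only over $\{bs\geq x_0\}$. We begin with an approximate section which is controlled very close to $S$.

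\begin{lemma}\label{start}
Let $b_0:=m^{-3}$. There is an approximate section $f$ such that $|f_i|^2\geq e^{m\varphi_0}$ on $S\cap U\cap B_i$ for all $i$, and
$$\|f\|'^{\,2}_{b_0}\leq I+o(1),\qquad\|\Delta f\|'_{b_0}=O(\kappa).$$
\end{lemma}

\begin{proof}
We first work on $\wh S$, using \eqref{nice}. Given $y\in\wh S$, choose an index $j$ such that $q^{-1}(B_j)$ contains a ball of fixed radius about $y$. On this ball, multiply a local equation of $mD_1$ by the exponential of $m$ times the holomorphic Taylor polynomial of order two of the corresponding potential of $\omega_1$. We get a holomorphic function $P_y$ with
$$|P_y(x)|^2=e^{m\varphi_0(x)}\exp\big(-m\,|x-y|^2_{\omega_1}+O(m|x-y|^3)\big).$$
Let $\zeta_y$ be a cut-off function near $y$, at a fixed small scale. On $q^{-1}(B_i'')\subset\wh S$, the form $\dbar(g_{ij}\zeta_yP_y)$ is exponentially small in $m$ relative to $e^{m\varphi_0/2}$. This open set is weakly pseudoconvex, and the weight $m(\rho_i+\varphi_0)$ defines a metric of curvature $m\omega_1$ on $\mathcal O(-mD_1)$. By H\"ormander's estimate, $g_{ij}\zeta_yP_y$ becomes holomorphic after a correction which is exponentially small relative to $e^{m\varphi_0/2}$. This holds in $L^2$, and hence locally uniformly.

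The integral $m^{n-k}\int|\zeta_yP_y(x)|^2e^{-m\varphi_0(x)}\,\omega_1^{n-k}(y)$ tends to a positive constant, uniformly in $x$. We replace it by a fine Riemann sum and normalize. The corrected functions then form tuples $f_i$ such that
\begin{equation}\label{onS}
e^{m\varphi_0}\leq|f_i|^2\leq(1+o(1))e^{m\varphi_0},\qquad|f_i-g_{il}f_l|^2\leq C\kappa^2e^{m\varphi_0}
\end{equation}
over $B_i'$ and $B_i'\cap B_l'$ respectively. The second inequality comes from $g_{il}g_{lj}=(1+O(\kappa))g_{ij}$. We extend $f_i$ from $S\cap U\cap B_i'$ to $B_i'$ by Theorem \ref{stein}, with $dv=e^{-\rho_i}\mu$. Near the closure of $q^{-1}(B_i)$ in $\wh X$, the extension and its first derivatives are bounded by $e^{Cm}$.

Since $u_m\geq-M$, it follows from \eqref{tight} that the set $\{\tau<-m^2\}$ contributes at most $e^{Cm-am^2}$ to the two squared norms. Let $x$ be a point with $\tau(x)\geq-m^2$ and $s(x)\geq x_0m^3$, and let $x'$ be the point of $S$ nearest to $x$ in $X$. Then ${\rm dist}_\omega(x,x')\leq e^{-m^3/C}$, while ${\rm dist}_\omega(x,X\setminus U)\geq e^{-Cm^2}$. The ratio $\wh\omega/\omega$ is bounded by a negative power of the distance to $X\setminus U$. So $x'\in U$ and ${\rm dist}_{\wh\omega}(x,x')\leq e^{-m^2}$. By Lemma \ref{regul}, $u_m(x)\geq u(x')\geq\varphi_0(x')$. From \eqref{onS} we obtain
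\begin{align*}
|f(x)|^2e^{-(m-1)u_m(x)}&\leq(1+o(1))\,e^{\varphi_0(x')}+e^{Cm-m^2},\\
\Delta f(x)^2e^{-(m-1)u_m(x)}&\leq C\kappa^2e^{\varphi_0(x')}+e^{Cm-m^2}.
\end{align*}
The function $e^{\varphi_0}$ is bounded, and it is continuous on a Zariski open subset of $S$. Since $\mu_{b_0}\to\mu_S$ weakly, the lemma follows.
\end{proof}

The next lemma moves the estimate away from $S$. The auxiliary functions in its proof are those of B\l ocki and Guan--Zhou \cite{Bl}, \cite{GZ}.

\begin{lemma}\label{transfer}
Let $b=b(m)\to0$. Let $c'$ be either the density $c$, or a density $b'e^{-b't}$ which may depend on $m$. Assume that $c'(0)/b\to\infty$.
\begin{enumerate}
\item Suppose that $c'(0)/b=O(\kappa^{-1/4})$. Let $f$ be an approximate section with $\|f\|'_b=O(1)$ and $\|\Delta f\|'_b=O(\kappa^{1/2})$. Then there is an approximate section $F$ such that $F_i=f_i$ on $S\cap U\cap B_i$, $\|\Delta F\|_{c'}=o(1)$, and
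$$\|F\|^2_{c'}\leq(1+\ve)(C_{c'}+3\ve)\|f\|'^{\,2}_b+o(1).$$
\item For every holomorphic tuple $e$ on a single $B_i$, there is a holomorphic tuple $e'$ on $B_i$ with $e'=e$ on $S\cap U\cap B_i$ and $\|e'\|_{c'}\leq C\|e\|_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c_0(t):=c'(t)+\ve be^{-bt}$, and define
$$c_1(t):=\ve+\frac{c_0(0)}\delta+\int_0^tc_0,\qquad c_2(t):=\frac{c_1(0)}\delta+\int_0^tc_1,$$
$$\eta:=\frac{c_2}{c_1},\qquad\chi:=-\log c_1,\qquad\lambda:=\frac{c_1}{c_0}\,\dot\eta,$$
where a dot denotes the derivative in $t$. The function $c_1^2-c_0c_2$ is positive at $0$, and it is increasing because $c_0$ decreases. Hence $\dot\eta>0$ and $\eta\geq1/\delta$. One checks that
\begin{equation}\label{ode}
\eta\dot\chi-\dot\eta=-1,\qquad\eta\ddot\chi-\ddot\eta=\frac{\dot\eta^2}\lambda,\qquad\eta+\lambda=\frac{c_1}{c_0}.
\end{equation}
For large $m$ we have $\ve\leq c_1\leq C_{c'}+3\ve$. We compose all these functions with
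$$\varsigma:=\int_0^s\big(1-\vartheta(bt)\big)dt\leq\min(s,x_1/b).$$
Then $c_0(\varsigma)\geq c'(s)$ and $c_0(\varsigma)\geq\ve be^{-x_1}$. In particular $\eta+\lambda\leq C/b$.

Multiply the metric of $L\otimes K_X^{-1}$ by $e^{s-\chi(\varsigma)}$. By \eqref{ode} and \eqref{positive}, the form $\Gamma$ of Lemma \ref{solve} is
\begin{align*}
\Gamma&=\eta\,(\Theta_m+dd^cG)-dd^c\varsigma\\
&=\eta\Big(\Theta_m+\Big(1+\frac{1-\vartheta(bs)}\eta\Big)dd^cG\Big)+b\vartheta'(bs)\sqrt{-1}\,\partial s\wedge\dbar s\\
&\geq\eta\sigma\wh\omega+b\vartheta'(bs)\sqrt{-1}\,\partial s\wedge\dbar s .
\end{align*}
On $U^*$ we use the K\"ahler metric $\varpi:=\sigma\wh\omega+dd^ce^{-bs}$. For small $b$ it satisfies
$$\varpi\geq\frac\sigma2\,\wh\omega+b^2e^{-bs}\sqrt{-1}\,\partial s\wedge\dbar s,$$
so that $|\dbar\vartheta(bs)|_\varpi\leq C$. We apply Lemma \ref{solve} to $g:=\dbar\vartheta(bs)\wedge\wt f$. Here $H^2\leq C/b$. Since $\langle[\Gamma,\Lambda]^{-1}g,g\rangle\leq b\vartheta'(bs)|\wt f|^2$, we have
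$$A^2\leq(1+\ve)(C_{c'}+3\ve)\|f\|'^{\,2}_b .$$
The form $Dg=-\dbar\vartheta(bs)\wedge D\wt f$ is supported in $\{x_0\leq bs\leq x_1\}$, where $e^s\mu\leq Cb^{-1}\mu_b$. So $\|Dg\|_*^2\leq C\kappa/b$ by \eqref{smoothing}. We obtain $v$ such that
\begin{equation}\label{vest}
\|v\|^2_{c'}\leq A^2,\qquad\|v\|_*^2\leq C/b,\qquad\|g-Dv\|^2_*\leq C\kappa^{1/2}/b .
\end{equation}

On $B_i\cap U^*$ we have
$$\dbar\big(\vartheta(bs)f_i-v_i\big)=(f_i-\wt f_i)\,\dbar\vartheta(bs)+(g-Dv)_i+A_iv_i ,$$
and the square of the norm $\|\cdot\|_*$ of this form is at most $C\kappa^{1/2}/b$. If we add the bounded function $e^{-bs}$ to the weight of $\|\cdot\|_*$, its curvature becomes at least $\varpi$. H\"ormander's estimate therefore gives $e_i$ with $\|e_i\|_*^2\leq C\kappa^{1/2}/b$ such that
$$F_i:=\vartheta(bs)f_i-v_i-e_i$$
is holomorphic on $B_i\cap U^*$. Being locally $L^2$, it is holomorphic on $B_i$. Near each point of $S\cap U\cap B_i$, the function $|F_i-f_i|^2e^s$ is integrable. Hence $F_i=f_i$ there.

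Finally, $\|e_i\|_{c'}^2\leq c'(0)\|e_i\|_*^2=O(\kappa^{1/4})$. On $\{bs\geq x_0\}$ the ratio $c'(s)/be^{-bs}$ tends to $0$ uniformly, so $\|\vartheta(bs)f\|_{c'}=o(1)\|f\|'_b$. Thus $F_i=-v_i+o(1)$ in the norm $\|\cdot\|_{c'}$. Together with \eqref{vest} and $|v_i-g_{ij}v_j|\leq C\kappa|v|$, this proves (1).

For (2) we run the same argument on $B_i\cap U^*$, with $\dbar$ in place of $D$ and $e$ in place of $\wt f$. Now $\dbar g=0$ and $\dbar^2=0$, so Lemma \ref{solve} gives $\dbar v=g$ exactly. We take $e':=\vartheta(bs)e-v$. No upper bound on $c'(0)/b$ is needed.
\end{proof}

Lemma \ref{transfer}(1) makes $\Delta f$ larger, so it cannot be iterated directly. The next lemma restores its hypothesis.

\begin{lemma}\label{reset}
Let $b=b(m)\in(0,1]$, and let $f$ be an approximate section with $\|f\|_b=O(1)$ and $\|\Delta f\|_b=o(1)$. There is an approximate section $f'$ with $\|f'_i-f_i\|_b=o(1)$ for all $i$, and $\|\Delta f'\|_b=O(\kappa^{1/2})$.
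\end{lemma}

\begin{proof}
Apply Lemma \ref{solve} to $g:=D\wt f$, with the norm $\|\cdot\|_b$, with $\varpi=\wh\omega$ and with $\eta=\lambda=1$. By \eqref{positive} for $\ell=1-b$ and by \eqref{smoothing}, we have $A=o(1)$. Moreover $\|Dg\|_b=\|D^2\wt f\|_b=O(\kappa)$. We get $v$ with $\|v\|_b=o(1)$ and $\|D(\wt f-v)\|_b^2=O(\kappa)$. Hence $\|\dbar(\wt f_i-v_i)\|^2_b=O(\kappa)$. By H\"ormander's estimate there are $e_i$ with $\|e_i\|_b^2=O(\kappa)$ such that $f_i':=\wt f_i-v_i-e_i$ is holomorphic. Since $\wt f-v$ is a global section of $L$, the family $f'$ has the required properties.
\end{proof}

\begin{proposition}\label{approxOT}
There is an approximate section $F$ such that $|F_i|^2\geq e^{m\varphi_0}$ on $S\cap U\cap B_i$ for all $i$, and
$$\|\Delta F\|_c=o(1),\qquad\|F\|_c^2\leq(1+C'\ve)\,C_c\,I+o(1),$$
where $C'$ does not depend on $\ve$.
\end{proposition}

\begin{proof}
Fix an integer $J\geq12/\nu$, and put $b_j:=m^{-3+3j/J}$ for $0\leq j<J$. The ratios $b_{j+1}/b_j$ and $1/b_{J-1}$ are all equal to $m^{3/J}\leq\kappa^{-1/4}$. Start with the approximate section $f$ of Lemma \ref{start}. For $j=0,\dots,J-2$, apply Lemma \ref{transfer}(1) with $b=b_j$ and $c'=b_{j+1}e^{-b_{j+1}t}$, and then Lemma \ref{reset} with $b=b_{j+1}$. At each of these steps $C_{c'}=1+o(1)$. Finish by applying Lemma \ref{transfer}(1) with $b=b_{J-1}$ and $c'=c$. As $J$ is fixed, the result satisfies the two estimates of the proposition.

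On $S\cap U\cap B_i$, its $i$-th component differs from $f_i$ by the sum of the $J-1$ changes made in Lemma \ref{reset}. Each change is a holomorphic tuple on $B_i$ whose norm $\|\cdot\|_{b_j}$ is $o(1)$ for the relevant $j$. By Lemma \ref{transfer}(2), it agrees on $S\cap U\cap B_i$ with a holomorphic tuple whose norm $\|\cdot\|_c$ is $o(1)$. We subtract these tuples. Then $F_i=f_i$ on $S\cap U\cap B_i$, and the estimates are preserved.
\end{proof}

\subsection{From approximate sections to currents}

Choose compact sets $Q_i\subset B_i$ and smooth functions $\xi_i:X'\to[-1,0]$ with two properties: $\xi_i=-1$ outside a compact subset of the interior of $Q_i$, and the interiors of the sets $\{\xi_i=0\}$ cover $X'$. Fix $C_0>0$ with $dd^c\xi_i\geq-C_0\omega'$.

We would like to patch the functions $\log|F_i|^2$. Their differences are not small near the zeros of the $F_i$, so we first construct a global majorant of the errors.

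\begin{lemma}\label{majorant}
There is a constant $C_1\geq C_0$, independent of $m$, with the following property. For every approximate section $F$ with $\|\Delta F\|_c<\infty$ there is a function $w$ on $X'$, which is $(m+C_1)\omega'$-psh or identically $-\infty$, such that
$$e^w\geq|F_i-g_{ij}F_j|^2\ \hbox{ on }Q_i\cap Q_j,\qquad\int e^{w-(m-1)u_m}d\mu_c\leq C\|\Delta F\|_c^2.$$
\end{lemma}

\begin{proof}
In this proof holomorphic functions may take values in a separable Hilbert space. The measure $\mu_c$ is comparable to $\mu_b$, where $b$ is the smallest exponent occurring in $c$. So we may use the norm $\|\cdot\|_b$.

\smallskip
\noindent\emph{Claim.} Let $Q$ be a compact subset of an open set $O\subset B_i$, and let $e$ be holomorphic on $O$. For every $j$ there is a holomorphic $\wt e$ on $B_j$ with $|\wt e|\geq|e|$ on $Q\cap B_j$ and $\|\wt e\|_b\leq C\|e\|_b$.
\smallskip

Cover $Q$ by finitely many small pieces and take a direct sum. We may thus assume that there is a closed embedding $\iota$ of $O$ in the ball of radius $3$ in some $\mathbb C^d$, with $|\iota|\leq1/2$ on $Q$. Let $\mathbb B$ be the unit ball of $\mathbb C^d$. Let $\zeta$ be a cut-off function supported in $O$ and equal to $1$ where $|\iota|\leq2$. On $B_j\times\mathbb B$ consider
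$$\Psi(x,y):=d\,\zeta(x)\log\big(|\iota(x)-y|^2/16\big)\leq0.$$
This function has logarithmic poles along the graph $\Sigma=\{y=\iota(x)\}$, which is closed, and $dd^c\Psi\geq-C\,dd^c(\rho_j+|y|^2)$. We remove from $B_j$ a hypersurface containing $B_j\setminus U^*$. We then apply Theorem \ref{stein}, component by component, to the function $g_{ji}e$ on $\Sigma$ and to the volume form
$$e^{-m\rho_j-(m-1)u_m-C(1+\delta)(\rho_j+|y|^2)}\,\mu_b\otimes d\lambda(y).$$
Its Ricci curvature satisfies the hypotheses by \eqref{positive}. We obtain a holomorphic function $e'(x,y)$ with $e'(x,\iota(x))=g_{ji}e(x)$ and $\int_{\mathbb B}\|e'(\cdot,y)\|_b^2\,d\lambda(y)\leq C\|e\|_b^2$. Regard $x\mapsto e'(x,\cdot)$ as a holomorphic function with values in $L^2(\mathbb B)$. By the mean value inequality in $y$, a fixed multiple of it has the required properties. This proves the claim.

Apply the claim to all the differences $F_i-g_{il}F_l$, with $Q=Q_i\cap Q_l$, and take direct sums. We get functions $e_j^{0}$ on $B_j$ which dominate these differences on $Q_i\cap Q_l\cap B_j$. Applying it repeatedly, we get $e_j^{1},e_j^{2},\dots$ such that, for some constant $C_2\geq1$ independent of $m$,
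$$|e_j^{r+1}|\geq|e_i^{r}|\ \hbox{ on }Q_i\cap B_j,\qquad\sum_j\|e_j^{r}\|_b^2\leq C_2^{r+1}\|\Delta F\|_b^2 .$$
Let $a:=1+\log C_2$, and let $w$ be the upper semicontinuous regularization of
$$x\longmapsto\sup\big\{\log|e_j^{r}(x)|^2+a(\xi_j(x)-r):\ r\geq0,\ x\in Q_j\big\}.$$
Near a point of $\partial Q_j$ we have $\xi_j=-1$, and $\xi_l=0$ for some $l$. There the term with indices $(r,j)$ is dominated by the term with indices $(r+1,l)$. So the supremum is locally a supremum of $(m+aC_0)\omega'$-psh functions. Its exponential is at most $\sum_{r,j}e^{-ar}|e_j^r|^2$, where the $j$-th terms are restricted to $Q_j$. This sum is bounded and satisfies the integral estimate. The terms with $r=0$ give the lower bound for $w$. We take $C_1:=aC_0$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{core}]
Let $F$ and $w$ be given by Proposition \ref{approxOT} and Lemma \ref{majorant}. Since $u_m\leq-1/2$, we have $\int|F_j|^2d\mu\leq Ce^{-m/2}$. Cover $Q_j$ by finitely many open sets on which $\rho_j$ oscillates by less than $1/4$. The $L^2$ bound on these sets shows that $|F_j|\leq1$ on $Q_j$ for large $m$.

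Put $w':=w-2\log(1-e^{-\ve/2})$, and define on $X'$
$$u'(x):=\max\Big\{-M,\ \frac{w'(x)}{m+C_1},\ \max_{j:\,x\in Q_j}\frac{\log|F_j(x)|^2+\ve\xi_j(x)}{m+C_0\ve}\Big\}.$$
Each term is $\omega'$-psh where it is defined. To see that $u'$ is $\omega'$-psh, we check that the $j$-th term is dominated by another term near $\partial Q_j$. Near a point of $\partial Q_j$ we have $\xi_j=-1$, and $\xi_l=0$ for some $l$. Where $e^{-\ve}|F_j|^2\leq|F_l|^2$, the $l$-th term dominates the $j$-th. At the other points of $Q_j$ we have $|F_j-g_{jl}F_l|\geq(1-e^{-\ve/2})|F_j|$, hence $\log|F_j|^2\leq\min(w',0)$. There the $j$-th term is at most $w'/(m+C_1)$, because $C_0\ve\leq C_1$.

At a point of $S\cap U$, choose $l$ with $\xi_l=0$. Since $\varphi_0\leq u<0$, we have $u'\geq m\varphi_0/(m+C_0\ve)\geq\varphi_0$. So $u'$ satisfies \eqref{constraints}, and it competes with $u$. By \eqref{amgm} and Lemma \ref{regul}(3),
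$$\int e^ud\mu_c\leq\int e^{u'}d\mu_c\leq\Big(1-\frac1m\Big)\int e^ud\mu_c+O(m^{-2})+\frac1m\int e^{mu'-(m-1)u_m}d\mu_c .$$
Since $u'\geq-M$, we have $mu'\leq(m+a)u'+aM$ for every $a\geq0$. Applying this to the term which realizes the maximum, we get
$$e^{mu'}\leq e^{-mM}+e^{C_1M}e^{w'}+e^{C_0\ve M}|F|^2 .$$
As $u_m\geq-M$, the last two inequalities give
$$\int e^ud\mu_c\leq O(m^{-1})+e^{-M}\mu_c(X)+C\|\Delta F\|_c^2+e^{C_0\ve M}\|F\|^2_c .$$
We let $m\to\infty$ and then $\ve\to0$. By Proposition \ref{approxOT} we obtain \eqref{target}. This completes the proof of Proposition \ref{core}, and hence of Theorems \ref{weighted} and \ref{main}.
\end{proof}

\section{Consequences and comments}

\subsection{Proof of Theorem \ref{fibration}}

We use the notation \eqref{rel}, and we set $d:=\dim Y$. The first lemma is what the argument of \cite[\S3.3]{Pa} proves. We recall that argument briefly.

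\begin{lemma}\label{upper}
There is a constant $C$ such that $\varphi\leq C$ for all $y\in Y_0$ and all $\varphi\in\PSH(X_y,\theta|_{X_y})$ with $\int e^\varphi dV_y\leq1$.
\end{lemma}

\begin{proof}
Let $\Omega\subset X$ be a coordinate ball lying over a chart of $Y$, and let $\phi$ be the psh weight of $\varphi$ on $\Omega_y:=\Omega\cap X_y$. Then $\int_{\Omega_y}e^\phi|dz/dt|^2\leq C$. Fix $x\in\Omega_y$ in a smaller concentric ball. Extension from the point $x$ gives holomorphic functions $f_m$ on $\Omega_y$ with
$$\int_{\Omega_y}|f_m|^2e^{-(m-1)\phi}\Big|\frac{dz}{dt}\Big|^2\leq1,\qquad|f_m(x)|^2\geq a\,e^{(m-1)\phi(x)},$$
where $a>0$ does not depend on $m$. By H\"older's inequality, $\int|f_m|^{2/m}|dz/dt|^2\leq C$. The $L^{2/m}$ extension theorem \cite{BP2} and the mean value inequality in $\Omega$ give $|f_m(x)|^{2/m}\leq C$, uniformly in $m$, $x$ and $y$. Now let $m\to\infty$.
\end{proof}

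We will use the following result.

\begin{theorem}[\cite{LPWZ}]\label{lpwz}
Consider a proper submersion from a K\"ahler manifold onto a disk. Let $\beta'$ be a K\"ahler form on the total space such that $c_1(K_{X_t})+\{\beta'\}|_{X_t}$ is big for every $t$. Then the volume of this class does not depend on $t$. Moreover, the fiberwise singular $\beta'$-twisted K\"ahler--Einstein potentials define a closed positive current in the relative adjoint class.
\end{theorem}

\begin{lemma}\label{star}
For every $\ve>0$ there is a function in $\PSH(X,\theta+\ve\omega)$ which is not identically $-\infty$ on any fiber over $Y_0$.
\end{lemma}

\begin{proof}
Put $\alpha_{y,\ve}:=\{\theta+\ve\omega\}|_{X_y}$. Consider a relatively compact disk in $Y_0$ which contains a point $y_0$ where $\alpha_{y_0,0}$ is pseudo-effective. Let $\ve_0$ be the infimum of the $\ve>0$ such that $\alpha_{y,\ve}$ is big for all $y$ in the disk. Suppose that $\ve_0>0$. For $\ve>\ve_0$, Theorem \ref{lpwz} gives $\vol(\alpha_{y,\ve})\geq\vol(\alpha_{y_0,\ve_0})>0$. Apply the transcendental Morse inequality \cite{To} to the nef parts of approximate Zariski decompositions of $\alpha_{y,\ve}$. Their degrees with respect to $\omega$ are uniformly bounded, so $\vol(\alpha_{y,\ve-a})\geq\vol(\alpha_{y,\ve})-Ca$ for $a>0$, uniformly in $y$ and in $\ve$ near $\ve_0$. This contradicts the definition of $\ve_0$. Hence $\ve_0=0$. Since $Y_0$ is connected by chains of such disks, $\alpha_{y,\ve}$ is big for all $y\in Y_0$ and all $\ve>0$.

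Fix $\ve>0$. The fiberwise K\"ahler--Einstein potentials twisted by $\beta+\ve\omega$ define a function $\phi$ on $X_0$. The integral $\int_{X_y}e^\phi dV_y=\vol(\alpha_{y,\ve})$ is constant, so $\phi$ is bounded above by Lemma \ref{upper}, applied to $\beta+\ve\omega$. By Theorem \ref{lpwz}, the local weights of $\phi$ are subharmonic on all complex lines of a product chart. They are therefore upper semicontinuous \cite{Av}, hence psh. Being bounded above, $\phi$ extends to $X$.
\end{proof}

\begin{proof}[Proof of {\rm(i)}]
The statement does not depend on $dV_Y$, so we take $dV_Y=d\lambda(t)$ near $y$. By a regularized maximum and a rescaling, we find a K\"ahler form on $Y$ which equals $dd^c|t|^2$ on some ball $\{|t|<3r_0\}$. We take $r_0$ so small that $dV_Y=d\lambda$ on this ball. Given $r<r_0$, we replace the potential $|t|^2$ by a smooth convex function of $\log|t|^2$ which is constant for $|t|\leq r$, has positive second derivative for $|t|>r$, and equals $|t|^2$ for $|t|\geq2r$. We obtain a closed semi-positive form $\omega_r$ on $Y$ which vanishes on $\overline B$ and is positive definite elsewhere.

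Fix $\ve,\delta>0$. Let $G_Y\leq0$ be smooth on $Y\setminus\{y\}$ and equal to $d\log(|t|^2/r^2)-\ve$ near $\overline B$. Put $G:=G_Y\circ p$. Near $\overline B$ we have $\Ric(dV_Y)=0$ and $dd^cG_Y\geq0$. So for large $N$ the form
$$\beta_N:=\beta+p^\star\big(\Ric(dV_Y)+N\omega_r\big)$$
satisfies \eqref{curv}. We have $\beta_N-\Ric(dV)=\theta+Np^\star\omega_r$, and this form equals $\theta$ over $B$. Condition $(\star)$ holds for $S=X_y$ by Lemma \ref{star}, and $dV[G]=e^\ve\lambda(B)\,dV_y$. Theorem \ref{weighted} gives an extension $\Phi$ of $\varphi$ such that, for all $b\in(0,1]$,
$$b\int_{p^{-1}(B)}e^\Phi\Big(\frac r{|t|}\Big)^{2d(1-b)}dV\leq\Big(1+\frac b\delta\Big)e^\ve\lambda(B)\int_{X_y}e^\varphi dV_y .$$
We take a limit on $p^{-1}(B)$ as $\ve\to0$ and $\delta\to\infty$. The limit is $\geq\varphi$ on $X_y$, and it satisfies these inequalities without the factor $(1+b/\delta)e^\ve$. The case $b=1$ is the required estimate. Letting $b\to0$ shows, as in Section \ref{reduction}, that the limit equals $\varphi$ on $X_y$.
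\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
By Lemma \ref{star}, the adjoint class is pseudo-effective on all fibers over $Y_0$. By Lemma \ref{upper}, $\varphi_{\rm can}$ is bounded above.

We check that it is upper semicontinuous on $X_0$. Let $x_j\to x$, and let $\varphi_j$ be an almost extremal function at $x_j$. We may assume that $\varphi_j(x_j)$ has a finite limit. In local product charts, a subsequence converges in $L^1_{\rm loc}$ to a $\theta$-psh function $\varphi$ on the fiber through $x$, with $\int e^\varphi dV_{p(x)}\leq1$. Hartogs' lemma gives $\lim\varphi_j(x_j)\leq\varphi(x)\leq\varphi_{\rm can}(x)$. In particular $\varphi_{\rm can}$ is $\theta$-psh on each fiber.

Let $t\mapsto x(t)$ be a local holomorphic section of $p$ near $y\in Y_0$, and let $\rho$ be a local potential of $\theta$. Take $\varphi$ on $X_y$ with $\int e^\varphi dV_y\leq1$, and let $\Phi$ be its extension given by (i). By the definition of $\varphi_{\rm can}$,
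$$\Phi(x(t))\leq\varphi_{\rm can}(x(t))+\log\int_{X_t}e^\Phi dV_t .$$
By (i) and Jensen's inequality, the last term has mean $\leq0$ on $B$. Since $(\Phi+\rho)(x(t))$ is psh, we obtain
$$(\varphi+\rho)(x(0))\leq\frac1{\lambda(B)}\int_B(\varphi_{\rm can}+\rho)(x(t))\,d\lambda(t).$$
Take the supremum over $\varphi$. We see that $(\varphi_{\rm can}+\rho)(x(t))$ satisfies the mean value inequality on small balls, at every point and in every linear coordinate system. So it is psh. In a product chart, every complex line lies in a fiber or in the image of a section. Hence $\varphi_{\rm can}$ is $\theta$-psh on $X_0$. As it is bounded above, it extends to $X$.
\end{proof}

\subsection{Proof of Corollary \ref{kahler}}

Choose $a\geq1$ with $\Ric(dV)\geq-a\omega$ and $dd^cG\geq-a\omega$. For $m\geq4a$, the form $\beta:=m\omega+\Ric(dV)$ satisfies \eqref{curv} with $\delta=m/2a$. We apply Theorem \ref{main} to $\theta=m\omega$ and to the function $m\varphi$. \qed

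\begin{rem}
As in \cite{Pa}, the total space in Theorem \ref{fibration} is compact, and we do not prove the corresponding statement for an arbitrary K\"ahler family over a disk. The two main uses of compactness are the existence of the canonical model and the upper bound for the extremal potential of Section \ref{extremal}. It would also be interesting to remove the minimal model program from the proof of Theorem \ref{main}. It supplies a strictly positive metric with minimal singularities. This is what allows us to divide by $m+C_1$ instead of $m$, at a bounded cost, in the last step of Section 3.
\end{rem}

\end{document}
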